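\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The Alt--Caffarelli--Friedman formula on $\RCD$ spaces]{On the Alt--Caffarelli--Friedman formula on $\RCD$ spaces and applications}
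\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp, dimension-free Alt--Caffarelli--Friedman monotonicity formula on $\RCD(K,\infty)$ spaces, show that it characterizes the lower Ricci bound, and extend to this setting the Caffarelli--Jerison--Kenig estimate. As a consequence, minimizers of two-phase, multiphase and vectorial Bernoulli functionals on $\RCD(K,N)$ spaces are locally Lipschitz. This includes Lipschitz regularity up to the Neumann boundary of any convex Euclidean domain.
\end{abstract}

\maketitle

\section{Introduction}

A one-sided bound on the Laplacian carries little regularity by itself: a subharmonic function need not even be continuous. Much more can be said about two such functions with disjoint supports. Alt, Caffarelli and Friedman \cite{ACF} discovered that, for non-negative subharmonic functions on $\R^n$ with $u_1u_2=0$, the quantity
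\[
r\mapsto\frac1{r^4}\int_{B_r}\frac{|\nabla u_1|^2}{|x|^{n-2}}\di x\int_{B_r}\frac{|\nabla u_2|^2}{|x|^{n-2}}\di x
\]
is non-decreasing. Thus the two functions cannot both be steep at the same place. Caffarelli \cite{C93} found a version of this formula involving the heat kernel, and Caffarelli, Jerison and Kenig \cite{CJK} proved that the quantity above stays bounded if one only knows that $\Delta u_i\ge-1$. Much of the theory of free boundary problems with several phases rests on these results. We show that they follow from a lower Ricci bound, with no further assumption on the geometry:
\begin{itemize}
\item[1)] Caffarelli's formula holds in sharp form on every $\RCD(K,\infty)$ space, see Theorem \ref{thm:mono};
\item[2)] The monotonicity characterizes the curvature bound, and on $\RCD(0,N)$ spaces the equality case forces a splitting, see Theorems \ref{thm:converse} and \ref{thm:rigid};
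\item[3)] The Caffarelli--Jerison--Kenig estimate holds on $\RCD(K,\infty)$ spaces with a universal constant, and in its local form on $\RCD(K,N)$ spaces, collapsed or not, see Theorems \ref{thm:cjk} and \ref{thm:local}.
\end{itemize}

Here is some background. The $\RCD$ condition \cite{AGS14,AGS15,EKS} is a synthetic lower bound on the Ricci curvature. It is satisfied by Ricci limits, by Alexandrov spaces and by convex subsets of $\R^n$. Gigli, Mondino and Semola \cite{GMS}, building on \cite{MS21}, proved that in finite dimension the distributional, comparison, viscosity and heat flow notions of Laplacian bound agree. Their motivation came from the regularity theory of two variational problems, minimal boundaries \cite{MS21} and harmonic maps \cite{MS22,G23}. A third one, the one-phase Bernoulli problem, was studied by Chan, Zhang and Zhu \cite{CZZ}, see also \cite{BW,W}.

For sign-changing minimizers a monotonicity formula has been missing. The Euclidean proofs use dilations, and the extensions we know of remain close to a dilation-invariant model. They cover operators with sufficiently regular coefficients \cite{MP}, smooth manifolds, with constants depending on the full curvature tensor \cite{TZ1,TZ2}, the vertex of an $\RCD(0,N)$ cone (in work of S.~Lin), and convex domains which approach their tangent cones at a Dini rate \cite{BJR}. These arguments do not apply to a general $\RCD$ space, where tangents may be neither unique nor conical and singular points may be dense.

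We give three applications:
\begin{itemize}
\item[a)] Minimizers of two-phase, multiphase and vectorial Bernoulli functionals with bounded measurable coefficients are locally Lipschitz on $\RCD(K,N)$ spaces (Theorem \ref{thm:lip});
\item[b)] They are Lipschitz up to the Neumann boundary of an arbitrary convex domain of $\R^n$ (Corollary \ref{cor:convex}). This removes the Dini condition from the theorem of Beck, Jerison and Raynor \cite{BJR};
\item[c)] Where two non-degenerate phases meet, every tangent space splits a line and every blow-up is a two-plane function. On non-collapsed spaces without boundary, the singular points of the space at which this happens have codimension at least three (Theorem \ref{thm:blowup}).
\end{itemize}

Several ideas are borrowed. The passage from an eigenvalue inequality to monotonicity is that of \cite{ACF,C93}. The Gaussian form of the Friedland--Hayman inequality \cite{FH} is due to Beckner, Kenig and Pipher, see \cite[Chapter 12]{CS}. The Gaussian isoperimetric inequality for heat kernel measures is due to Bakry and Ledoux \cite{BL}, and to Ambrosio and Mondino \cite{AM} on $\RCD$ probability spaces. The route to Lipschitz bounds follows \cite{ACF,BHP,CTV}. Our first observation is that the isoperimetry of the heat kernel can replace dilation invariance altogether. The second is an explicit monotone quantity for the inhomogeneous problem (Lemma \ref{lem:ode}), which replaces the dyadic iteration of \cite{CJK,EP} and involves no dimensional constant.
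\medskip

The applications use the finiteness of $N$, and we leave the following problem open.

\textbf{Open question:} are minimizers of the two-phase functional with bounded measurable coefficients locally Lipschitz on $\RCD(K,\infty)$ spaces?
\medskip

The standard calculus on $\RCD$ spaces is used without further comment.

\section{Preliminaries and notation}

Unless otherwise stated, $(X,\dist,\meas)$ is an $\RCD(K,\infty)$ space with full support, and $K^-:=\max\{-K,0\}$. We write $|\nabla f|$ for the minimal weak upper gradient, $\lip f$ for the slope and $\Lip f$ for the Lipschitz constant. As in \cite{GMS}, for $u\in W^{1,2}_{\rm loc}(\Omega)$ the inequality $\bD u\ge-\Lambda$ means that $\int\nabla u\cdot\nabla\varphi\di\meas\le\Lambda\int\varphi\di\meas$ for all non-negative $\varphi\in\Lip_c(\Omega)$. The lower right Dini derivative is denoted by $D_+$. A continuous function with $D_+\ge0$ everywhere is non-decreasing.

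The heat flow is $P_tf(x)=\int f\di\mu_{x,t}$, where the probability measures $\mu_{x,t}=p_t(x,\cdot)\meas$ depend continuously on $(x,t)$ in the distance $W_2$. We set
\begin{equation}\label{eq:tau}
\tau(t):=\int_0^te^{2Ks}\di s,\quad \sigma(t)^2:=2e^{-2Kt}\tau(t),\qquad\text{so that}\quad\frac{\tau'}{\tau}=\frac2{\sigma^2},\quad\sigma\sigma'=e^{-2Kt}.
\end{equation}
Let $\mathcal A$ be the class of Lipschitz functions on $X$, to which we add $W^{1,2}\cap L^\infty$ if $X$ is $\RCD(K,N)$ for some finite $N$. For $f\in\mathcal A$ and $t>0$ the function $P_tf$ is Lipschitz, $P_t|\nabla f|^2(x)$ is continuous in $t$, and
\begin{align}
\lip P_tf&\le e^{-Kt}P_t|\nabla f|&&\text{everywhere},\label{eq:BE}\\
2\tau(t)|\nabla P_tf|^2&\le P_tf^2-(P_tf)^2&&\meas\text{-a.e.}\label{eq:revP}
\end{align}
See \cite{AGS14,AGS15,Sav}; unbounded Lipschitz functions are reached by a cut-off. Conversely, an $\RCD(K',\infty)$ space on which \eqref{eq:revP} holds for all Lipschitz $f$ with bounded support is $\RCD(K,\infty)$ \cite{AGS15}.

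On $\RCD(K,N)$ spaces with $N<\infty$ we use the Bishop--Gromov inequality and three further estimates. They hold for $t\le1$ and $r\le8$, with $C=C(N,K^-)$. The first is the Gaussian bound \cite{JLZ}
\begin{equation}\label{eq:gauss}
p_t(x,y)\ge\frac{e^{-\dist^2(x,y)/3t}}{C\,\meas(B_{\sqrt t}(x))},\qquad
\big(p_t(x,\cdot)+\sqrt t\,|\nabla p_t(x,\cdot)|\big)(y)\le\frac{C\,e^{-\dist^2(x,y)/5t}}{\meas(B_{\sqrt t}(x))}.
\end{equation}
The second combines the Moser and Caccioppoli estimates (see \cite[Chapter 8]{BB}): if $u\ge0$ and $\bD u\ge-\Lambda$ in $B_{2r}(x)$, then
\begin{equation}\label{eq:moser}
\|u\|_{L^\infty(B_r(x))}+r\Big(\fint_{B_r(x)}|\nabla u|^2\di\meas\Big)^{1/2}\le C\fint_{B_{2r}(x)}u\di\meas+C\Lambda r^2.
\end{equation}
The third is the gradient estimate \cite{J}: if $-\Lambda\le\bD u\le\Lambda$ in $B_r(x)$, then
\begin{equation}\label{eq:grad}
\||\nabla u|\|_{L^\infty(B_{r/2}(x))}\le Cr^{-1}\|u\|_{L^\infty(B_r(x))}+C\Lambda r.
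\end{equation}

Finally, let $\gamma$ be the standard Gaussian measure on $\R$, let $\Phi$ be its distribution function, and let $I:=\Phi'\circ\Phi^{-1}$. Recall that $II''=-1$. For $a\in\R$ put
\[
\lambda(a):=\inf\Big\{\int(v')^2\di\gamma\ :\ v\in W^{1,2}(\gamma),\ \int v^2\di\gamma=1,\ v=0\text{ on }(-\infty,a]\Big\}.
\]
We call $(\ell_1,\ell_2)$ a \emph{Gaussian pair} if $\ell_1\ge\lambda(a)/2$ and $\ell_2\ge\lambda(-a)/2$ for some $a\in\R$.

\begin{lemma}\label{lem:1d}
Let $\delta:=\lambda(-1)/4$. Then $0<\delta\le1/4$, and every Gaussian pair satisfies:
\begin{itemize}
\item[i)] $\ell_1+\ell_2\ge1$, with equality only if $\ell_1=\ell_2=1/2$;
\item[ii)] $\ell_1+\ell_2\ge1+\delta$ if $\max\{\ell_1,\ell_2\}\ge1-\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\lambda$ is positive and non-decreasing. The eigenfunctions $z$ and $z^2-1$ show that $\lambda(0)=1$ and $\lambda(1)=2$. Moreover, $\lambda(a)$ is the first Dirichlet eigenvalue of $-\partial_z^2+z^2/4-1/2$ on $(a,\infty)$. Hence $\lambda$ is convex by the theorem of Brascamp and Lieb \cite[Section 6]{BrL}, and it is real analytic because the eigenvalue is simple. Being positive and non-constant, it is not affine, so it is strictly convex. Therefore $S(a):=\lambda(a)+\lambda(-a)$ is strictly increasing in $|a|$, with $S(0)=2$. This gives i).

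For ii), assume $\ell_1\ge1-\delta$. If $a\le1$, then $\ell_2\ge\lambda(-1)/2=2\delta$. If $a>1$, then $\ell_1+\ell_2\ge S(1)/2=1+2\delta$.
\end{proof}

\section{Pairs of subsolutions and monotonicity results}

\begin{definition}[Admissible pairs]\label{def:pair}
Let $T>0$ and $\Lambda_1,\Lambda_2\ge0$. Two continuous functions $u_1,u_2:X\times[0,T]\to[0,\infty)$ form a \emph{$(\Lambda_1,\Lambda_2)$-admissible pair} if $u_1u_2=0$, the functions $u_{i,t}:=u_i(\cdot,t)$ are Lipschitz uniformly in $t$, and
\begin{equation}\label{eq:sub}
u_{i,s}\le P_{t-s}u_{i,t}+\Lambda_i(t-s)\qquad\text{for }0\le s<t\le T.
\end{equation}
\end{definition}

\begin{remark}
Condition \eqref{eq:sub} is the heat flow formulation of $(\partial_t+\Delta)u_i\ge-\Lambda_i$, so time runs backwards. A time-independent Lipschitz function with $\bD u_i\ge-\Lambda_i$ on $X$ satisfies it. To see this, test against cut-offs of $P_s\rho$, with $\rho\ge0$ Lipschitz with bounded support, and integrate in $s$; compare with \cite[Section 4]{GMS}.
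\end{remark}

Given an admissible pair and a point $x\in X$, we set
\[
H_i(t):=P_tu_{i,t}^2(x),\qquad E_i(t):=P_t|\nabla u_{i,t}|^2(x),
\]
\[
J(t):=\frac1{\tau(t)^2}\int_0^tE_1(s)\di s\int_0^tE_2(s)\di s,\qquad\Psi(t):=\frac{H_1(t)H_2(t)}{\tau(t)^2}.
\]
On $\R^n$, $J$ is the functional introduced in \cite{C93}.

\begin{theorem}[Monotonicity formula]\label{thm:mono}
Let $(X,\dist,\meas)$ be an $\RCD(K,\infty)$ space. For every $(0,0)$-admissible pair and every $x\in X$, the functions $J$ and $\Psi$ are non-decreasing on $(0,T]$.
\end{theorem}

The result is sharp for each $K$. On $\R$ with the measure $e^{-Kz^2/2}\di z$, the pair $e^{Kt}z^+$, $e^{Kt}z^-$ has $\Psi\equiv1$ and $J\equiv1/4$ at $x=0$. In fact the curvature bound is necessary.

\begin{theorem}[Converse]\label{thm:converse}
Let $K,K'\in\R$ and let $(X,\dist,\meas)$ be an $\RCD(K',\infty)$ space. Assume that $\Psi$, defined with the constant $K$, is non-decreasing for all $(0,0)$-admissible pairs and all $x\in X$. Then $(X,\dist,\meas)$ is an $\RCD(K,\infty)$ space.
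\end{theorem}

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $(X,\dist,\meas)$ be an $\RCD(0,N)$ space with $N<\infty$. Assume that, for a time-independent $(0,0)$-admissible pair and a point $x$, the function $\Psi$ is a positive constant on an open interval. Then $X$ splits as a metric measure space as $\R\times Z$, with $x\in\{0\}\times Z$, and
\[
u_1(s,z)=\alpha s^+,\qquad u_2(s,z)=\beta s^-\qquad\text{for some }\alpha,\beta>0.
\]
\end{theorem}

\begin{theorem}[Caffarelli--Jerison--Kenig estimate]\label{thm:cjk}
There is a universal constant $C$ with the following property. For every $(\Lambda_1,\Lambda_2)$-admissible pair on an $\RCD(K,\infty)$ space, every $x\in X$ and every $t\in(0,T]$,
\[
J(t)+\Psi(t)\le C\prod_{i=1}^2\Big(\frac{H_i(T)}{\tau(T)}+e^{4K^-T}\Lambda_i^2\,\tau(T)\Big).
\]
\end{theorem}

The local version requires no continuity. In it, the role of $|x-y|^{2-n}$ is played by the weight $G_x(y):=\dist^2(x,y)/\meas(B_{\dist(x,y)}(x))$.

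\begin{theorem}[Local estimate]\label{thm:local}
Let $(X,\dist,\meas)$ be an $\RCD(K,N)$ space with $N<\infty$. Let $u_1,u_2\in W^{1,2}\cap L^\infty(B_{4R}(o))$ be non-negative, with $u_1u_2=0$ $\meas$-a.e.\ and $\bD u_i\ge-\Lambda_i$, where $\Lambda_i\ge0$. Put $M_i:=R^{-1}\|u_i\|_\infty+R\Lambda_i$. Then, for all $x\in B_R(o)$ and $0<r\le R$,
\[
\prod_{i=1}^2\frac1{r^2}\int_{B_r(x)}|\nabla u_i|^2G_x\di\meas+\prod_{i=1}^2\frac{\|u_i\|^2_{L^\infty(B_r(x))}}{r^2}\le C(N,K^-R^2)\,M_1^2M_2^2.
\]
\end{theorem}

\section{Proof of the monotonicity results}

We start from the isoperimetric inequality of \cite{BL,AM}. We include a short proof that does not require $\meas$ to be finite. Write $A^r:=\{\dist(\cdot,A)\le r\}$.

\begin{lemma}\label{lem:iso}
For every Borel set $A\subset X$, every $x\in X$ and all $t,r>0$,
\[
\Phi^{-1}\big(\mu_{x,t}(A^r)\big)\ge\Phi^{-1}\big(\mu_{x,t}(A)\big)+r/\sigma(t).
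\]
\end{lemma}

\begin{proof}
By exhaustion we can take $A$ bounded and non-empty. Let $g:=\min\{\dist(\cdot,A),r+1\}$. For $\eps>0$ and $c\in\R$ put $f_c:=\Phi((c-g)/\eps)$. This function is constant outside a bounded set, takes values in a compact subset of $(0,1)$, and satisfies $|\nabla f_c|\le\partial_cf_c=I(f_c)/\eps$. Set
\[
F:=P_tf_c,\qquad G:=P_t\partial_cf_c=\partial_cF,\qquad b:=(\eps^2+\sigma(t)^2)^{1/2},\qquad W:=bG-I(F).
\]
By \eqref{eq:BE} we have $|\nabla F|\le e^{-Kt}G$, and by \eqref{eq:tau} we have $b'=e^{-2Kt}/b$. The chain rule for the Laplacian gives
\[
(\partial_t-\Delta)W=\frac{e^{-2Kt}G}{b}-\frac{|\nabla F|^2}{I(F)}\ge-\frac{e^{-2Kt}G}{b\,I(F)}\,W.
\]
For $t>0$, $W$ is the sum of a positive function of $t$ and of a curve in $D(\Delta)$ which is locally Lipschitz in $L^2$ and tends to $0$ in $L^2$ as $t\downarrow0$. Hence $W^-$ belongs to $W^{1,2}$, vanishes outside a set of finite measure, and tends to $0$ in $L^2$ as $t\downarrow0$. Multiplying the last inequality by $W^-$ we get
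\[
\frac{\di}{\di t}\int(W^-)^2\di\meas\le-2\int|\nabla W^-|^2\di\meas\le0.
\]
So $W\ge0$ $\meas$-a.e., and everywhere by continuity. In other words $\partial_c\Phi^{-1}(P_tf_c(x))\ge1/b$.

We integrate in $c$ from $\eta$ to $r+\eta$, where $\eta\in(0,1)$, and let $\eps\downarrow0$. Since $\liminf P_tf_\eta(x)\ge\mu_{x,t}(A)$ and $\limsup P_tf_{r+\eta}(x)\le\mu_{x,t}(A^{r+\eta})$, the statement follows as $\eta\downarrow0$.
\end{proof}

\begin{lemma}[Friedland--Hayman inequality for the heat kernel]\label{lem:FH}
Let $f_1,f_2\in\mathcal A$ be non-negative, with $f_1f_2=0$ $\meas$-a.e.\ and $P_tf_i^2(x)>0$. Then the numbers
\[
\ell_i:=\frac{\sigma(t)^2\,P_t|\nabla f_i|^2(x)}{2\,P_tf_i^2(x)}
\]
form a Gaussian pair.
\end{lemma}

\begin{proof}
Write $\mu=\mu_{x,t}$ and $\sigma=\sigma(t)$. For $f\in\mathcal A$ let $f^*(z):=\inf\{c:\mu(\{f\le c\})\ge\Phi(z)\}$. This function is non-decreasing, and its law under $\gamma$ is the law of $f$ under $\mu$. We claim the following inequality of Ehrhard type \cite{Ehr}:
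\begin{equation}\label{eq:PS}
f^*\in W^{1,2}(\gamma),\qquad\int((f^*)')^2\di\gamma\le\sigma^2\int|\nabla f|^2\di\mu.
\end{equation}

First let $f$ be Lipschitz, and put $Q_\eps f(y):=\sup_{y'}\{f(y')-\dist^2(y,y')/2\eps\}$. Fix $z\in\R$ and $0<r<\rho$. The set $A:=\{f\ge f^*(z+r)\}$ has $\mu(A)\ge\Phi(-z-r)$, so $\mu(A^{\sigma\rho})>1-\Phi(z)$ by Lemma \ref{lem:iso}. On $A^{\sigma\rho}$ we have $f\ge f^*(z+r)-\sigma\rho\Lip f$ and $Q_\eps f\ge f^*(z+r)-\sigma^2\rho^2/2\eps$. Letting $\rho\downarrow r$, we find that $f^*$ is Lipschitz and that
\[
(Q_\eps f)^*(z)\ge f^*(z+r)-\frac{\sigma^2r^2}{2\eps}\qquad\text{for all }r\ge0.
\]
At points of differentiability of $f^*$ we choose $r=\eps(f^*)'(z)/\sigma^2$. Fatou's lemma gives
\begin{equation}\label{eq:PSlip}
\frac1{2\sigma^2}\int((f^*)')^2\di\gamma\le\liminf_{\eps\downarrow0}\int\frac{Q_\eps f-f}{\eps}\di\mu\le\frac12\int(\lip f)^2\di\mu.
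\end{equation}
The last step holds because $(Q_\eps f-f)/\eps$ is bounded by $(\Lip f)^2/2$ and its upper limit is at most $(\lip f)^2/2$.

For general $f\in\mathcal A$ we apply \eqref{eq:PSlip} to $P_sf$. By \eqref{eq:BE}, $\int(\lip P_sf)^2\di\mu\le e^{-2Ks}P_{t+s}|\nabla f|^2(x)$. As $s\downarrow0$ we have $P_sf\to f$ in $L^2(\mu)$, hence $(P_sf)^*\to f^*$ in $L^2(\gamma)$. Now \eqref{eq:PS} follows by lower semicontinuity.

Finally, define $a\in\R$ by $\mu(\{f_1>0\})=\Phi(-a)$. Then $\mu(\{f_2>0\})\le\Phi(a)$. Thus $f_1^*$ vanishes on $(-\infty,a]$ and $f_2^*$ vanishes on $(-\infty,-a]$. We conclude by \eqref{eq:PS} and the definition of $\lambda$.
\end{proof}

\begin{lemma}\label{lem:dini}
For a $(\Lambda_1,\Lambda_2)$-admissible pair, $H_i$ is continuous on $[0,T]$ and
\[
D_+H_i\ge2E_i-2\Lambda_i\sqrt{H_i}\qquad\text{on }(0,T).
\]
\end{lemma}

\begin{proof}
We drop the index $i$. Continuity follows from the $W_2$-continuity of $\mu_{x,t}$ and the uniform Lipschitz bound. Fix $t\in(0,T)$ and let $w_\eps:=P_\eps u_{t+\eps}$. By \eqref{eq:sub}, $w_\eps\ge(u_t-\Lambda\eps)^+$, so $w_\eps^2\ge u_t^2-2\Lambda\eps u_t$. Then \eqref{eq:revP} yields
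\[
P_\eps u_{t+\eps}^2\ge u_t^2-2\Lambda\eps u_t+2\tau(\eps)|\nabla w_\eps|^2\qquad\meas\text{-a.e.}
\]
Integrating with respect to $\mu_{x,t}$ we obtain
\[
H(t+\eps)-H(t)\ge2\tau(\eps)\int|\nabla w_\eps|^2\di\mu_{x,t}-2\Lambda\eps\sqrt{H(t)}.
\]
The functions $w_\eps$ are uniformly Lipschitz and converge pointwise to $u_t$, so their gradients converge weakly$^*$. Since $\mu_{x,t}\ll\meas$, the lower limit of the last integral is at least $E(t)$. It remains to notice that $\tau(\eps)/\eps\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mono}]
By Lemma \ref{lem:dini}, $H_i$ is non-decreasing and $A_i(t):=\int_0^tE_i\le H_i(t)/2$. Where $H_1H_2>0$, Lemmas \ref{lem:FH} and \ref{lem:1d} give
\begin{equation}\label{eq:key}
D_+\log(H_1H_2)\ge\frac{2E_1}{H_1}+\frac{2E_2}{H_2}=\frac{4(\ell_1+\ell_2)}{\sigma^2}\ge\frac4{\sigma^2}=(\log\tau^2)'.
\end{equation}
Hence $\Psi$ is non-decreasing. Where $A_1A_2>0$ we have, for a.e.\ $t$,
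\[
(\log A_1A_2)'=\frac{E_1}{A_1}+\frac{E_2}{A_2}\ge\frac{2E_1}{H_1}+\frac{2E_2}{H_2}\ge(\log\tau^2)'.
\]
Hence $J$ is non-decreasing as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Let $f$ be Lipschitz with bounded support, and fix $0<s<T$ and $x\in X$. Put $w_t:=P_{T-t}f$ and $V_t:=P_tw_t^2-(P_Tf)^2$. By Jensen's inequality, $(w_t-c)^+$ and $(w_t-c)^-$ form a $(0,0)$-admissible pair for every $c\in\R$. For this pair $H_1(t)+H_2(t)=V_t(x)+b$, where $b:=(P_Tf(x)-c)^2$. By continuity we can choose $c$ so that $H_1(s)=H_2(s)$. The monotonicity of $\Psi$ then gives
\[
V_T(x)+b\ge2\sqrt{H_1(T)H_2(T)}\ge\frac{\tau(T)}{\tau(s)}\big(V_s(x)+b\big).
\]
Since $\tau(T)\ge\tau(s)$, it follows that $V_T\ge\tau(T)V_s/\tau(s)$ on $X$. As $s\downarrow0$,
\[
\frac{V_s}{\tau(s)}=\frac2{\tau(s)}\int_0^sP_r|\nabla P_{T-r}f|^2\di r\longrightarrow2|\nabla P_Tf|^2\qquad\text{in }L^1(\meas).
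\]
We have obtained \eqref{eq:revP} with the constant $K$, so the space is $\RCD(K,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Fix $t$ in the given interval. Equality holds in \eqref{eq:key}, so $\ell_1=\ell_2=1/2$ by Lemma \ref{lem:1d}. That is, $H_i(t)=2tE_i(t)$. Choose $c>0$ so that $w:=u_1-cu_2$ has $P_tw(x)=0$. Since $u_1u_2=0$,
\[
2tP_t|\nabla w|^2(x)=P_tw^2(x)-(P_tw(x))^2=2\int_0^tP_{t-s}|\nabla P_sw|^2(x)\di s.
\]
On the other hand, we have the Bakry--Ledoux estimate \cite{EKS}
\[
|\nabla P_sw|^2+\frac{2s}N(\Delta P_sw)^2\le P_s|\nabla w|^2,
\]
which extends to Lipschitz functions by a cut-off. As the heat kernel is positive, we deduce that $\Delta P_sw=0$ and $|\nabla P_sw|^2=P_s|\nabla w|^2$ $\meas$-a.e., for a.e.\ $s\in(0,t)$. The first identity shows that $w=P_sw$ is harmonic, and in particular that $w(x)=0$. The second, together with \eqref{eq:BE}, gives $(P_s|\nabla w|)^2=P_s|\nabla w|^2$. Hence $|\nabla w|$ is a constant $\alpha$, which is positive because $w\not\equiv0$.

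By the functional form of Gigli's splitting theorem (\cite{G13}, \cite[Lemma 1.21]{ABS}), a harmonic function with unit gradient on an $\RCD(0,N)$ space is the first coordinate of a splitting $\R\times Z$. We apply this to $w/\alpha$, and recall that $u_1=w^+$ and $u_2=w^-/c$.
\end{proof}

For the inhomogeneous estimates we modify $\Psi$ in two ways. We truncate each $\sqrt{H_i}$ from below at the level where the source term dominates. We also add a bounded corrector, which pays for the source term when i) of Lemma \ref{lem:1d} is close to an equality.

\begin{lemma}\label{lem:ode}
Let $\Lambda_1,\Lambda_2>0$. Let $H_i:(0,T]\to[0,\infty)$ be continuous and bounded, and let $E_i\ge0$ be measurable. Assume that
\begin{equation}\label{eq:ode}
D_+H_i\ge2E_i-2\Lambda_i\sqrt{H_i}-2\Lambda_i^2t\qquad\text{on }(0,T),
\end{equation}
and that the numbers $\ell_i:=\sigma^2E_i/2H_i$ form a Gaussian pair whenever $H_1H_2>0$. Set
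\[
L_i:=e^{2K^-T}\Lambda_i,\qquad g_i:=\max\Big\{\sqrt{H_i},\ \frac4{\delta^2}L_i\tau\Big\},\qquad y_i:=\frac{L_i\tau}{g_i}\le\frac{\delta^2}4.
\]
Then the function
\[
\mathcal L:=\log\frac{g_1g_2}{\tau}+\frac2\delta(y_1+y_2)
\]
is non-decreasing. Moreover, for $t\in(0,T]$,
\begin{equation}\label{eq:odeconcl}
\frac{g_1(t)g_2(t)}{\tau(t)}\le e^\delta\,\frac{g_1(T)g_2(T)}{\tau(T)},\qquad\int_0^tE_i(s)\di s\le g_i(t)^2.
\end{equation}
\end{lemma}

\begin{proof}
We use $\tau$ as the time variable, and denote by $D$ the lower right Dini derivative with respect to it. Since $e^{-2Kt}\le e^{2K^-T}$ and $t\le e^{2K^-T}\tau$, inequality \eqref{eq:ode} gives
\[
DH_i\ge\frac{2\ell_iH_i}{\tau}-2L_i\sqrt{H_i}-2L_i^2\tau\qquad\text{where }H_i>0.
\]
Let $r_i:=\tau Dg_i/g_i$. At a given time, call the index $i$ \emph{small} if $g_i=4\delta^{-2}L_i\tau$, and \emph{large} otherwise. Then
\begin{equation}\label{eq:ri}
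r_i\ge1\quad\text{if $i$ is small},\qquad r_i\ge\ell_i-y_i-y_i^2\ge\ell_i-2y_i\quad\text{if $i$ is large}.
\end{equation}
Put $\theta_i:=2y_i/\delta\in(0,\delta/2]$. As a function of $(g_1,g_2,\tau)$, $\mathcal L$ has partial derivative $(1-\theta_i)/g_i>0$ in $g_i$. The chain rule therefore gives
\[
\tau D\mathcal L\ge c_1+c_2-1,\qquad c_i:=(1-\theta_i)r_i+\theta_i.
\]
If $i$ is small, then $c_i\ge1$. If $i$ is large, then
\[
c_i\ge(1-\theta_i)\ell_i+\theta_i(1-\delta)\ge0.
\]
So $c_1+c_2\ge1$ as soon as one index is small. Suppose that both are large, and use Lemma \ref{lem:1d}. If $\ell_1,\ell_2\le1-\delta$, then $c_1+c_2\ge\ell_1+\ell_2\ge1$. Otherwise $c_1+c_2\ge(1-\delta/2)(1+\delta)\ge1$. Thus $\mathcal L$ is non-decreasing. The first bound in \eqref{eq:odeconcl} follows, because $0\le\theta_1+\theta_2\le\delta$.

By \eqref{eq:ri}, $g_i+2L_i\tau$ is non-decreasing. Moreover $\Lambda_it\le L_i\tau(t)\le g_i(t)/64$. Hence $\sqrt{H_i(s)}\le2g_i(t)$ for $s\le t$. By \eqref{eq:ode}, $H_i$ is non-decreasing up to a linear function, so we can integrate \eqref{eq:ode} to get
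\[
2\int_0^tE_i\le H_i(t)+4\Lambda_it\,g_i(t)+\Lambda_i^2t^2\le2g_i(t)^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cjk}]
By approximation we may assume $\Lambda_1,\Lambda_2>0$. Lemmas \ref{lem:FH} and \ref{lem:dini} provide the hypotheses of Lemma \ref{lem:ode}. Both $J$ and $\Psi$ are at most $(g_1g_2/\tau)^2$, and we conclude by \eqref{eq:odeconcl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By scaling we take $R=1$, and we may assume $M_1,M_2>0$. Let $\chi:X\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $B_2(o)$ and to $0$ outside $B_3(o)$. Put $v_i:=\chi u_i\in\mathcal A$. For $x\in B_1(o)$ and $t\le1$ write $p:=p_t(x,\cdot)$. By \eqref{eq:gauss} and the Bishop--Gromov inequality,
\begin{equation}\label{eq:tail}
p+|\nabla p|\le\frac{Ct}{\meas(B_4(o))}\qquad\text{on }B_3(o)\setminus B_2(o).
\end{equation}
Let $H_i(t):=P_tv_i^2(x)$ and $E_i(t):=P_t|\nabla v_i|^2(x)$. By the Leibniz rule,
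\[
\frac12H_i'=-\frac12\int\nabla v_i^2\cdot\nabla p\di\meas
=E_i-\int\nabla u_i\cdot\nabla(\chi^2u_ip)\di\meas-\int u_i^2\big(p|\nabla\chi|^2+\chi\nabla\chi\cdot\nabla p\big)\di\meas.
\]
The Laplacian bound shows that the first integral on the right is at most $\Lambda_i\sqrt{H_i}$. By \eqref{eq:tail}, the second is at most $CM_i^2t$. Hence \eqref{eq:ode} holds with $T=1$ and with $CM_i$ in place of $\Lambda_i$. By Lemma \ref{lem:FH}, we can apply Lemma \ref{lem:ode}. Since $g_i(1)\le CM_i$, we get
\begin{equation}\label{eq:product}
\sqrt{H_1(t)H_2(t)}\le g_1(t)g_2(t)\le C\,t\,M_1M_2\qquad\text{for }t\le1.
\end{equation}

The lower bound in \eqref{eq:gauss}, integrated over $t\in[\dist^2(x,y)/2,\dist^2(x,y)]$, shows that $G_x\le C\int_0^{r^2}p_t(x,\cdot)\di t$ on $B_r(x)$. Therefore
\[
\int_{B_r(x)}|\nabla u_i|^2G_x\di\meas\le C\int_0^{r^2}E_i\le Cg_i(r^2)^2.
\]
For $r\le1/2$, \eqref{eq:moser} and \eqref{eq:gauss} give
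\begin{equation}\label{eq:supheat}
\|u_i\|_{L^\infty(B_r(x))}\le CP_{r^2}v_i(x)+C\Lambda_ir^2\le Cg_i(r^2).
\end{equation}
For $r>1/2$ the left-hand side is at most $M_i\le Cg_i(r^2)$. The statement now follows from \eqref{eq:product}.
\end{proof}

\section{Applications}

In this section $(X,\dist,\meas)$ is an $\RCD(K,N)$ space with $N<\infty$. We first isolate a criterion for Lipschitz regularity. Its third hypothesis says that each phase is balanced by the other ones, up to an error of codimension one.

\begin{theorem}\label{thm:criterion}
Let $u_1,\dots,u_k\in W^{1,2}\cap L^\infty(B_{4R}(o))$ be non-negative, with $u_iu_j=0$ for $i\ne j$. Put $\hat u_i:=u_i-\sum_{j\ne i}u_j$. Assume that, for some $\Lambda,\Theta\ge0$ and every $i$:
\begin{itemize}
\item[i)] $\bD u_i\ge-\Lambda$ in $B_{4R}(o)$;
\item[ii)] $\bD u_i\le\Lambda$ in every open set on which $u_i$ has positive essential infimum;
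\item[iii)] for every non-negative $\varphi\in\Lip_c(B_{4R}(o))$,
\[
-\int\nabla\hat u_i\cdot\nabla\varphi\di\meas\le(\Lambda\sup\varphi+\Theta\Lip\varphi)\,\meas(\{\varphi>0\}).
\]
\end{itemize}
Then each $u_i$ has a $CM$-Lipschitz representative on $B_{R/4}(o)$, where $C=C(N,K^-R^2,k)$ and $M:=R^{-1}\max_i\|u_i\|_\infty+R\Lambda+\Theta$.
\end{theorem}

\begin{proof}
We scale to $R=1$ and keep the notation $\chi,v_i,p$ of the proof of Theorem \ref{thm:local}.
\smallskip

\emph{Step 1.} We show that, for $t\le1$ and $\meas$-a.e.\ in $B_1(o)$,
\begin{equation}\label{eq:step1}
P_tv_i\ge u_i-CMt,\qquad P_t(\chi\hat u_i)\le\hat u_i+CM\sqrt t.
\end{equation}
For $w\in\{u_i,\hat u_i\}$ and $x\in B_1(o)$ we have
\[
\partial_tP_t(\chi w)(x)=-\int\nabla w\cdot\nabla(\chi p)\di\meas+\int(p\nabla w-w\nabla p)\cdot\nabla\chi\di\meas.
\]
By \eqref{eq:tail} and \eqref{eq:moser}, the last integral has modulus at most $CM$. For $w=u_i$, the first term on the right is at least $-\Lambda$ by i). Integration in $t$ gives the first inequality in \eqref{eq:step1}.

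For $w=\hat u_i$ we write $\chi p=\sum_{j\ge0}\varphi_j$, where
\[
\varphi_j:=\Big(1-\Big|\frac{\dist(x,\cdot)}{\sqrt t}-j\Big|\Big)^+\chi p.
\]
Only the indices with $(j+1)\sqrt t\le6$ contribute. By \eqref{eq:gauss}, the Sobolev-to-Lipschitz property and the Bishop--Gromov inequality,
\[
\sup\varphi_j+\Lip\varphi_j\le\frac{Ce^{-j^2/10}}{\sqrt t\,\meas(B_{\sqrt t}(x))},\qquad\meas(\{\varphi_j>0\})\le C(j+1)^N\meas(B_{\sqrt t}(x)).
\]
Applying iii) to each $\varphi_j$ and summing, we get $\partial_tP_t(\chi\hat u_i)(x)\le CM/\sqrt t$. This gives the second inequality.
\smallskip

\emph{Step 2.} We show that
\begin{equation}\label{eq:step2}
|P_tv_i-u_i|\le CM\sqrt t\qquad\text{in }B_1(o),\quad\text{for }t\le1.
\end{equation}
By \eqref{eq:product}, there is a constant $C_0$ such that $P_tv_i\,P_tv_j\le C_0^2M^2t$ on $B_1(o)$ whenever $i\ne j$. So, at a point where $P_tv_i>C_0M\sqrt t$, we have $P_tv_j\le C_0M\sqrt t$ for all $j\ne i$. At $\meas$-a.e.\ such point, \eqref{eq:step1} gives
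\[
P_tv_i=P_t(\chi\hat u_i)+\sum_{j\ne i}P_tv_j\le u_i+CM\sqrt t.
\]
At the remaining points this upper bound is trivial. The lower bound is in \eqref{eq:step1}, so \eqref{eq:step2} holds $\meas$-a.e. It follows that $P_tv_i$ converges uniformly on $B_1(o)$, as $t\downarrow0$, to a continuous representative of $u_i$. For this representative \eqref{eq:step1} and \eqref{eq:step2} hold everywhere in $B_1(o)$.
\smallskip

\emph{Step 3.} If $z\in B_1(o)$ and $u_i(z)=0$, then \eqref{eq:supheat} and \eqref{eq:step2} give
\begin{equation}\label{eq:linear}
\sup_{B_r(z)}u_i\le CMr\qquad\text{for }r\le1/2.
\end{equation}
Let $x\in B_{1/2}(o)$ with $u_i(x)>0$, and let $r\le1/4$ be the largest radius such that $u_i>0$ on $B_r(x)$. Then $u_i\le CMr$ on $B_r(x)$. This is trivial if $r=1/4$, and otherwise it follows from \eqref{eq:linear} at a zero of $u_i$ at distance $r$ from $x$. By i) and ii) we can apply \eqref{eq:grad}, which gives $|\nabla u_i|\le CM$ on $B_{r/2}(x)$.

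Since $|\nabla u_i|=0$ $\meas$-a.e.\ on $\{u_i=0\}$, we have $|\nabla u_i|\le CM$ $\meas$-a.e.\ in $B_{1/2}(o)$. A cut-off and the Sobolev-to-Lipschitz property complete the proof.
\end{proof}

With $\Theta=0$, the criterion applies to the segregated states of Conti, Terracini and Verzini \cite{CTV} with bounded reaction terms. We now apply it to Bernoulli problems.

Let $\Omega\subset X$ be open, and let $\mathcal C$ be either $\R^k$ or
\[
\Sigma_k:=\{\xi\in[0,\infty)^k:\ \xi_i\xi_j=0\text{ for }i\ne j\}.
\]
Let $f\in L^\infty(\Omega;\R^k)$, and let $Q:\Omega\times\{-1,0,1\}^k\to\R$ be bounded and Borel. For $U\in W^{1,2}_{\rm loc}(\Omega;\mathcal C)$ and $\Omega'\Subset\Omega$ set
\[
\mathcal F(U;\Omega'):=\int_{\Omega'}\Big(\sum_{i=1}^k|\nabla U_i|^2+2f\cdot U+Q(\cdot,\sgn U_1,\dots,\sgn U_k)\Big)\di\meas.
\]
We say that $U$ is a \emph{local minimizer} if $\mathcal F(U;\Omega')\le\mathcal F(V;\Omega')$ for every $\Omega'\Subset\Omega$ and every $V\in W^{1,2}_{\rm loc}(\Omega;\mathcal C)$ equal to $U$ outside $\Omega'$. The choice $\mathcal C=\R$ gives the two-phase problem of \cite{ACF}, $\mathcal C=\R^k$ the vectorial problem, and $\mathcal C=\Sigma_k$ the multiphase problem. No sign condition is imposed on $Q$.

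\begin{theorem}\label{thm:lip}
Let $(X,\dist,\meas)$ be an $\RCD(K,N)$ space with $N<\infty$. Every local minimizer $U$ of $\mathcal F$ is locally Lipschitz in $\Omega$. If $B_{8R}(o)\Subset\Omega$, then
\begin{equation}\label{eq:lip}
\Lip\big(U|_{B_{R/4}(o)}\big)\le C(N,K^-R^2,k)\Big(\frac1R\fint_{B_{8R}(o)}|U|\di\meas+R\|f\|_\infty+\|Q\|_\infty^{1/2}\Big).
\end{equation}
\end{theorem}

\begin{proof}
If $\mathcal C=\Sigma_k$ we let $u_i:=U_i$. If $\mathcal C=\R^k$ we fix a component $U_l$ and consider the two functions $u_1:=U_l^+$ and $u_2:=U_l^-$. We check the hypotheses of Theorem \ref{thm:criterion} with $\Lambda=\|f\|_\infty$ and $\Theta=(2\|Q\|_\infty)^{1/2}$. Let $\varphi\in\Lip_c(\Omega)$ be non-negative.

For $\eta>0$ put $\theta(s):=\min\{1,(s-\eta)^+/\eta\}$. If $|\eps|\sup\varphi<\eta$, replacing $u_i$ by $u_i+\eps\varphi\,\theta(u_i)$ respects the constraint and changes no sign. Differentiating at $\eps=0$ we get
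\[
\Big|\int\theta(u_i)\nabla u_i\cdot\nabla\varphi\di\meas+\int\varphi\,\theta'(u_i)|\nabla u_i|^2\di\meas\Big|\le\Lambda\int\varphi\di\meas.
\]
For small $\eta$ this gives ii). Dropping the second integral, which is non-negative, and letting $\eta\downarrow0$, we get i). In particular \eqref{eq:moser} bounds $u_i$ on $B_{4R}(o)$.

To prove iii), let $\eps>0$. We replace $u_i$ by $(\hat u_i+\eps\varphi)^+$, and $u_j$ by $(u_j-\eps\varphi)^+$ for $j\ne i$. The new functions still have disjoint positivity sets. The sum of the squares of the gradients changes from $|\nabla\hat u_i|^2$ to $|\nabla(\hat u_i+\eps\varphi)|^2$, and $U$ moves by at most $\eps\varphi$. By minimality,
\[
0\le2\eps\int\nabla\hat u_i\cdot\nabla\varphi\di\meas+\big(\eps^2(\Lip\varphi)^2+2\eps\Lambda\sup\varphi+2\|Q\|_\infty\big)\meas(\{\varphi>0\}).
\]
Optimizing in $\eps$ yields iii). Now \eqref{eq:lip} follows from Theorem \ref{thm:criterion} and \eqref{eq:moser}.
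\end{proof}

\begin{corollary}\label{cor:convex}
Let $D\subset\R^n$ be any convex open set, and let $B\subset\R^n$ be an open ball. Assume that $U\in W^{1,2}(D\cap B;\mathcal C)$ minimizes $\mathcal F$ among the maps that agree with it near $\partial B$, with no condition on $\partial D$. Then $U$ is locally Lipschitz in $\overline D\cap B$, and \eqref{eq:lip} holds on balls of $\overline D$ with a constant depending only on $n$ and $k$.
\end{corollary}

\begin{proof}
With the Euclidean distance and the Lebesgue measure, $\overline D$ is an $\RCD(0,n)$ space, and its Sobolev space is $W^{1,2}(D)$. Apply Theorem \ref{thm:lip} to the relatively open set $\Omega=\overline D\cap B$.
\end{proof}

Our last result describes the points where two phases meet. It shows, for instance, that in a convex polytope they never meet at a vertex. For $k=2$ the setting is that of the scalar two-phase problem for $U_1-U_2$.

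\begin{theorem}\label{thm:blowup}
Let $(X,\dist,\meas)$ be an $\RCD(K,N)$ space with $N<\infty$. Let $\mathcal C=\Sigma_k$, and let the last term of $\mathcal F$ be $\sum_iq_i\mathbf 1_{\{U_i>0\}}$, where the $q_i$ are bounded Borel functions with $q_i\ge q>0$. Let $U$ be a local minimizer and put
\[
\Gamma:=\Omega\cap\partial\{U_1>0\}\cap\partial\{U_2>0\}.
\]
\begin{itemize}
\item[i)] Let $x\in\Gamma$, and let $(Y,y)$ be a tangent space at $x$, obtained along radii $r_j\downarrow0$. Then, along a subsequence, $U/r_j$ converges locally uniformly to $(\alpha s^+,\beta s^-,0,\dots,0)$. Here $\alpha,\beta>0$, and $s$ is the first coordinate of a splitting $Y=\R\times Z$ with $s(y)=0$. Moreover $x\notin\partial\{U_i>0\}$ for $i\ge3$.
\item[ii)] If $N\ge3$, $\meas=\mathcal H^N$ and $X$ has no boundary, then the set of points of $\Gamma$ that are singular points of $X$ has Hausdorff dimension at most $N-3$.
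\end{itemize}
\end{theorem}

\begin{proof}
\emph{Step 1: non-degeneracy.} We claim that there is $c>0$ such that, for every $x\in\Omega\cap\partial\{U_i>0\}$ and all small $r$,
\begin{equation}\label{eq:nondeg}
\sup_{B_{2r}(x)}U_i\ge cr.
\end{equation}
For $B_r(z)\Subset\Omega$ with $r\le1$, put $S(r):=r^{-1}\sup_{B_r(z)}U_i$. Let $\eta$ be a $4/r$-Lipschitz cut-off, equal to $1$ on $B_{r/4}(z)$ and to $0$ outside $B_{r/2}(z)$. Replacing $U_i$ by $(1-\eta)U_i$ and using minimality and \eqref{eq:moser}, we get
\[
q\,\meas\big(\{U_i>0\}\cap B_{r/4}(z)\big)\le C(S(r)+\Lambda r)^2\meas(B_r(z)),
\]
where $\Lambda=\|f\|_\infty$. A second application of \eqref{eq:moser} gives
\[
S(r/8)\le Cq^{-1}S(r)(S(r)+\Lambda r)^2+C\Lambda r.
\]
Hence there are $c,r_0>0$ such that $S(r)\le c$ and $r\le r_0$ imply $S(r/8)\le c$. By iteration, they imply $U_i(z)=0$. Choosing $z\in B_r(x)$ with $U_i(z)>0$, we obtain \eqref{eq:nondeg}.
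\smallskip

\emph{Step 2: proof of i).} After a scaling, $B_8(x)\Subset\Omega$. We use the notation of the proof of Theorem \ref{thm:local}, with $o=x$ and $u_i=U_i$. By Theorem \ref{thm:lip} the functions $v_i$ are Lipschitz, and they vanish at $x$. Hence $H_i(t)\le Ct$. By \eqref{eq:nondeg} and the first inequality in \eqref{eq:supheat}, we also have $H_i(t)\ge t/C$ for small $t$ and $i=1,2$. So, in Lemma \ref{lem:ode}, $g_i=\sqrt{H_i}$ for small $t$, $y_i\to0$, and $\mathcal L$ is bounded. As $\mathcal L$ is monotone, the limit
\[
\Psi_0:=\lim_{t\downarrow0}t^{-2}H_1(t)H_2(t)
\]
exists, and it is positive and finite.

Along a subsequence, $v_i/r_j$ converges locally uniformly to a non-negative Lipschitz function $w_i$ on the $\RCD(0,N)$ space $Y$, and $w_iw_l=0$ for $i\ne l$. The heat kernels of the rescaled spaces converge to that of $Y$ \cite{AHT}, with uniform Gaussian bounds. Passing to the limit in the first inequality of \eqref{eq:step1} and in the definition of $\Psi_0$, we find that
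\[
P_tw_i\ge w_i\quad\text{on }Y,\qquad P_tw_1^2(y)\,P_tw_2^2(y)=\Psi_0t^2,\qquad\text{for all }t>0.
\]
By Theorem \ref{thm:rigid}, $Y=\R\times Z$, $w_1=\alpha s^+$ and $w_2=\beta s^-$. For $i\ge3$ the function $w_i$ vanishes on $\{s\ne0\}$, hence everywhere. By \eqref{eq:nondeg} this excludes $x\in\partial\{U_i>0\}$.
\smallskip

\emph{Step 3: proof of ii).} Recall from \cite{DPG} that the singular points are those where the volume density $\vartheta$ is less than $1$, and that $\vartheta$ is lower semicontinuous under non-collapsed convergence. If ii) fails, there are $d>N-3$ and $\eps>0$ such that $A:=\Gamma\cap\{\vartheta\le1-\eps\}$ has $\mathcal H^d(A)>0$. Choose $x\in A$ and $r_j\downarrow0$ with $\inf_jr_j^{-d}\mathcal H^d_\infty(A\cap B_{r_j}(x))>0$, and blow up along a subsequence as in i).

The sets $A\cap\overline B_{r_j}(x)$ subconverge to a compact set $A_\infty\subset\R\times Z$. By upper semicontinuity of the Hausdorff content, $\mathcal H^d_\infty(A_\infty)>0$. On $A_\infty$ we have $w_1=w_2=0$ and $\vartheta\le1-\eps$. So $A_\infty\subset\{0\}\times\mathcal S$, where $\mathcal S$ is the singular set of $Z$. The absence of boundary is stable under non-collapsed convergence \cite{BNS}, so $Z$ is a non-collapsed $\RCD(0,N-1)$ space without boundary. By \cite{DPG}, $\mathcal S$ has Hausdorff dimension at most $N-3$, a contradiction.
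\end{proof}

\begin{remark}
The bound in ii) is attained. Let $Z$ be the product of $\R^{N-3}$ with a two-dimensional cone of angle less than $2\pi$, and let $X=\R\times Z$. For $f=0$ and $q_1=q_2=1$, the map $U=(s^+,s^-)$ minimizes on each line $\R\times\{z\}$, hence on $X$. Here $\Gamma=\{0\}\times Z$ meets the singular set of $X$ in a copy of $\R^{N-3}$.
\end{remark}

\end{document}
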